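\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CP}{{\mathbb CP}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\Ww}{{\mathcal W}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\p}{{\partial}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\proof}[1]{\noindent{\bf Proof#1:\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Fibrations with elliptic fiber:\\ monodromy, splitting and torsion}
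\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract}

Let $F$ be a space whose cohomology over a field $k$ is an evenly graded,
finite dimensional complete intersection. For $k=\Q$ the simply connected
examples are the positively elliptic spaces. Suppose that the characteristic
of $k$ is zero or exceeds $\chi(F)$. We show that Deligne's two theorems on
smooth projective families hold for every fibration with fiber $F$: the
monodromy is semisimple, and the Leray--Serre spectral sequence degenerates.
Nothing is assumed about the base or the structural group, and the bound on
the characteristic is sharp. The underlying fact is that the graded
automorphism group of such an algebra is a finite extension of a torus. It
follows that the group of self-equivalences of a finite positively elliptic
complex is virtually abelian. We also prove that every elliptic space of
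homotopy Euler characteristic $-1$ has a pure minimal model.

\medskip

\noindent
keywords: cohomology of fibrations, monodromy, elliptic space, complete
intersection, self-equivalence, Frobenius map

\tableofcontents

\section{Introduction and main results}

We begin with the splitting theorem and then state the algebraic result on
which it rests. After that come applications to self-equivalences and to
elliptic spaces that have cohomology in odd degrees. Throughout,
$\pi:P\to B$ is a fibration with path connected fiber $F$ over a connected
CW complex.

\subsection{Monodromy and cohomological splitting}

Let $\Hh^t$ be the local system on $B$ formed by the groups $H^t(F)$. For a
smooth projective family and rational coefficients, Deligne proved that the
spectral sequence of $\pi$ degenerates \cite{D1}, extending work of Blanchard
\cite{Bl}, and that each $\Hh^t$ is semisimple \cite{D2}.

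Lalonde--McDuff \cite{LM} call a fibration {\it c-split} if
$H^*(P)\cong H^*(B)\otimes H^*(F)$. Starting from \cite{LMP,Mc}, they show
that Hamiltonian bundles over many bases are rationally c-split. For
coefficients of positive characteristic, this has been extended to the base
$S^2$ by Abouzaid--McLean--Smith \cite{AMS} and to stably rational bases by
Bai--Pomerleano--Xu \cite{BPX}. These results allow any symplectic fiber and
restrict the base. Lalonde--McDuff compare their problem with Halperin's
conjecture, which restricts the fiber instead. We work with Halperin's class
of fibers.

\begin{defn}\rm
A {\it complete intersection} over a field $k$ is a finite dimensional graded
algebra $A=k[x_1,\dots,x_n]/(f_1,\dots,f_n)$, where the $x_i$ have positive
degrees and the $f_j$ are homogeneous of positive degrees.
\end{defn}

A simply connected space $F$ is {\it elliptic} if $H^*(F;\Q)$ and
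$\pi_*(F)\otimes\Q$ are finite dimensional, and {\it positively elliptic} if
also $\chi(F)>0$. By Halperin \cite{Ha}, it is positively elliptic exactly
when $H^*(F;\Q)$ is a complete intersection concentrated in even degrees.
Coadjoint orbits, Bott towers and simply connected biquotients of equal rank
are examples.

\begin{thm}\label{thm:split}
Suppose that $H^*(F;k)$ is a complete intersection concentrated in even
degrees, and that the characteristic of $k$ is $0$ or greater than $\chi(F)$.
Then every fibration $\pi:P\to B$ with fiber $F$ has the following properties.
\begin{itemize}
\item[(i)] The local systems $\Hh^t=H^t(F;k)$ are semisimple. The image of
$\pi_1(B)$ in $\Aut\,H^*(F;k)$ consists of elements that are diagonalizable
over $\bar k$, and it has an abelian normal subgroup whose index is finite
and nonzero in $k$.
\item[(ii)] For each local system $\Vv$ of finite dimensional $k$-vector
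spaces on $B$, the spectral sequence with coefficients in $\Vv$ degenerates
at $E_2$. There are isomorphisms, natural in $\Vv$,
$$
H^m(P;\pi^*\Vv)\;\cong\;\bigoplus_t H^{m-t}(B;\Vv\otimes\Hh^t).
$$
\end{itemize}
\end{thm}

\begin{cor}\label{cor:int}
Let $F$ be a finite complex with $\chi(F)>0$, and put $L=\Z[1/\chi(F)!]$.
Suppose that $H^*(F;L)$ is free over $L$ and has the form
$L[x_1,\dots,x_n]/(f_1,\dots,f_n)$, with generators of positive even degree
and homogeneous relations. If $\pi_1(B)$ acts trivially on it, then
$H^*(P;L)\cong H^*(B;L)\otimes H^*(F;L)$ as $H^*(B;L)$-modules.
\end{cor}

For every prime $p$, part $(ii)$ of the theorem fails in characteristic $p$
for a Hamiltonian bundle with $\chi(F)=p$: see Example~\ref{ex:p}. The
monodromy can be infinite, so it cannot in general be removed by passing to a
finite cover of $B$: see Example~\ref{ex:inf}.

For $k=\Q$ and trivial monodromy, part $(ii)$ is Halperin's conjecture
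\cite[\S39]{FHT}. We prove this case along the way but claim no priority for
it. The subject of this paper is what lies beyond it: monodromy, torsion, and
the structure theorems below.

\subsection{Symmetries of complete intersections}

\begin{thm}\label{thm:alg}
Let $A$ be a complete intersection over a field $k$ whose characteristic is
$0$ or greater than $\dim_kA$. Then:
\begin{itemize}
\item[(i)] every derivation of $A$ of negative degree is zero;
\item[(ii)] every nilpotent derivation of $A$ of degree $0$ is zero;
\item[(iii)] the group $G$ of graded automorphisms of $A\otimes\bar k$ has no
unipotent element other than $1$. Its identity component $G^0$ is a torus,
and the order of $G/G^0$ is nonzero in $k$.
\end{itemize}
\end{thm}

Over $\Q$, statement $(i)$ is Meier's reformulation \cite{Me} of Halperin's
conjecture. Published cases include three generators \cite{Lu}, homogeneous
spaces \cite{ST}, relations of large degree \cite{CYZ}, and formal dimension
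at most $20$ \cite{KW}. Jacobian algebras are treated in the recent preprints
\cite{CLYZ,Ma}.

In characteristic $0$, statement $(ii)$ contains $(i)$. Indeed, if $D$ has
degree $-m$ then $z^mD$ is a nilpotent derivation of degree $0$ on
$A\otimes k[z]/(z^{m+1})$, where $\deg z=1$. The closest predecessor of
$(iii)$ is the theorem of Kraft--Procesi \cite{KP} that $G^0$ is solvable in
characteristic $0$. Solvability was another conjecture of Halperin; see
Perepechko \cite{Pe} for the ungraded version. It leaves room for unipotent
monodromy, and so does not suffice for Theorem~\ref{thm:split}.

The proof takes place in characteristic $p$. Order the relations by degree,
and let $X_j$ be the reduced variety $f_1=\dots=f_j=0$. If the ramification
is tame, a vector field that is tangent to $X_{j-1}$ and annihilates $f_j$
is tangent to $X_j$. A field tangent to the point $X_n$ vanishes there. We
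apply this to the successive leading terms of a derivation, expanded in
powers of the roots $f_j^{1/q}$, where $q$ is a large power of $p$. Such
expansions exist because the $q$-th roots of all polynomials again form a
polynomial ring. This way of using the Frobenius map is familiar from tight
closure theory \cite{HH}.

\subsection{The action of self-equivalences}

Let $\Ee(F)$ be the group of homotopy classes of self-equivalences of a
finite complex $F$. Let $\Ee_\#(F)$ be the subgroup that acts trivially on
$\pi_i(F)$ for $i\le\dim F$. Call a complete intersection {\it decomposable}
if it has a presentation, with no linear terms in the relations, in which
$f_1,\dots,f_m$ involve only $x_1,\dots,x_m$ for some $0<m<n$. This is the
algebraic form of being the total space of a fibration of positively elliptic
spaces, the situation studied by Markl \cite{Mar}.

\begin{thm}\label{thm:self}
Let $F$ be a finite positively elliptic complex. Then:
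\begin{itemize}
\item[(i)] $\Ee(F)$ has a finitely generated abelian subgroup of finite index;
\item[(ii)] $\Ee_\#(F)$ is finite;
\item[(iii)] $\Ee(F)$ is finite unless $H^*(F;\C)$ is decomposable.
\end{itemize}
\end{thm}

Part $(ii)$ answers a question of Arkowitz and Lupton. The same answer is
announced in Benkhalifa's preprint \cite{Be}, which we do not use.

\subsection{Implications for other elliptic spaces}

The {\it homotopy Euler characteristic} of an elliptic space is
$$
\chi_\pi=\dim(\pi_{\rm even}\otimes\Q)-\dim(\pi_{\rm odd}\otimes\Q).
$$
It is never positive, and it vanishes exactly in the positively elliptic
case. A minimal model $(\Lambda V,d)$ is {\it pure} if $dV^{\rm even}=0$ and
$dV^{\rm odd}\subset\Lambda V^{\rm even}$, in other words if it is the Koszul
complex of a list of polynomials. Halperin \cite{Ha} showed that
$\chi_\pi=0$ forces purity. We extend his theorem as far as it can go.

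\begin{thm}\label{thm:pure}
The minimal model of every elliptic space with $\chi_\pi=-1$ is isomorphic to
a pure one.
\end{thm}

This fails for $\chi_\pi=-2$: see Example~\ref{ex:nonpure}. The proof uses a
vanishing theorem for arbitrary finite dimensional graded algebras,
Proposition~\ref{prop:omega}. That proposition also gives a splitting result
for all fibers whose cohomology is evenly graded and satisfies Poincar\'e
duality: see Corollary~\ref{cor:defect}.

\section{Derivations of complete intersections}

Here we prove Theorem~\ref{thm:alg}. Write
$$
S=k[x_1,\dots,x_n],\qquad \fm=(x_1,\dots,x_n),\qquad
I=(f_1,\dots,f_n),\qquad A=S/I,
$$
and put $w_i=\deg x_i$, $d_j=\deg f_j$ and $\ell=\dim_kA$. All derivations
are $k$-linear.

We use the following standard facts \cite{BH}. The $f_j$ are algebraically
independent, and $S$ is free over $k[f_1,\dots,f_n]$ on any homogeneous lift
of a basis of $A$. The Hilbert series of $A$ is
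$\prod(1-t^{d_j})/\prod(1-t^{w_i})$. The algebra $A$ satisfies Poincar\'e
duality with top degree $\sum d_j-\sum w_i$.

A relation with a linear term can be used to eliminate a variable. We may
therefore assume in this section that
\begin{equation}\label{eq:min}
f_j\in\fm^2\ \mbox{ for all } j,\qquad d_1\le\dots\le d_n .
\end{equation}

\subsection{Tame ramification}

The first lemma is a classical property of tame extensions; compare
Seidenberg \cite{Se} in characteristic $0$.

\begin{lemma}\label{le:tame}
Let $k$ have characteristic $p$, and let $O$ be the localization of
$k[y_0,\dots,y_m]$ at the prime $(y_0)$. Let $K$ be a field extension of
$k(y_0,\dots,y_m)$ of degree less than $p$. Denote by $\widetilde O$ the
integral closure of $O$ in $K$, and by $\fn$ the radical of
$y_0\widetilde O$. Then for $l\ge1$ the derivation $\p=\p/\p y_l$ extends
uniquely to $K$, and $\p\,\fn\subset\fn$.
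\end{lemma}

\proof{} The extension is separable. Hence $\p$ extends uniquely, and
$\widetilde O$ is a semilocal Dedekind domain that is finite over $O$. Let
$O'$ be its localization at a maximal ideal, and let $t$ be a uniformizer of
$O'$. As $\fn$ is the intersection of the ideals $tO'$, it is enough to show
that $\p(tO')\subset tO'$.

Write $y_0=\epsilon t^e$ with $\epsilon$ a unit. Both $e$ and the residue
degree are less than $p$. So $e$ is invertible and the residue extension is
separable. By Nakayama's lemma $dt$ generates $\Omega_{O'/O}$. Therefore $dt$
and the $dy_i$ generate $\Omega_{O'/k}$, and
$$
\p\,O'\subset O'\,\p t+O'.
$$
Since $\p y_0=0$, we have
$e\,\p t=-t\,\p\epsilon/\epsilon\in tO'\,\p t+tO'$. Every element of $e+tO'$
is a unit, so $\p t\in tO'$. It follows that $\p\,O'\subset O'$ and
$\p(tO')\subset tO'$. \QED

\subsection{Tangency and the Frobenius map}

In this subsection $k$ is perfect of characteristic $p>\ell$. Let
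$\fr_j\subset S$ be the radical of $(f_1,\dots,f_j)$, so that $\fr_0=0$ and
$\fr_n=\fm$. For a power $q$ of $p$, put
$$
R=S^{1/q}=k[x_1^{1/q},\dots,x_n^{1/q}],\qquad u_j=f_j^{1/q},\qquad
U_j=(u_1,\dots,u_j)R .
$$
The ring $R$ is graded by nonnegative rational numbers and is free over $S$.
The $q$-th power map is a ring isomorphism $R\to S$ that takes $u_j$ to
$f_j$. Hence, if $H$ is a graded complement to $U_n$ in $R$, multiplication
gives an isomorphism
\begin{equation}\label{eq:free}
k[u_1,\dots,u_n]\otimes H\;\cong\;R .
\end{equation}
In particular, a polynomial in the $u_i$ that stays nonzero on setting
$u_1=\dots=u_j=0$ is not a zero divisor on $R/U_j$.

\begin{lemma}\label{le:tangent}
For all sufficiently large $q$ the following holds. If $1\le j\le n$ and
$\xi:S\to R$ is a derivation such that
$$
\xi(\fr_{j-1})\subset U_{j-1}\qquad\mbox{and}\qquad \xi(f_j)\in U_{j-1},
$$
then $\xi(\fr_j)\subset U_j$.
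\end{lemma}

\proof{} We first write down finitely many identities that involve neither
$q$ nor $\xi$. Fix $j$, and put
$$
Q=k[f_j,\dots,f_n],\qquad W=Q\setminus f_jQ,\qquad O=W^{-1}Q,\qquad
T=S/\fr_{j-1}.
$$
The ring $S/(f_1,\dots,f_{j-1})$ is free of rank $\ell$ over $Q$. So its
reduction $T$ is finite and torsion free over $Q$, of rank at most $\ell$.
Thus $T$ embeds in $K=T\otimes_Q{\rm Frac}(Q)$, which is a product of field
extensions of ${\rm Frac}(Q)$ of degrees less than $p$.

Let $\widetilde O$ be the integral closure of $O$ in $K$, and let $\fn$ be
the radical of $f_j\widetilde O$. Since $\widetilde O$ is finite over $O$ and
$K=(W^{-1}T)[1/f_j]$, some power of $f_j$ multiplies $\widetilde O$ into
$W^{-1}T$. Hence some power of $\fn$ lies in $f_jW^{-1}T$.

Let $g$ belong to a fixed finite generating set of $\fr_j$. Its image in $K$
lies in $\fn$. The module $\Omega_{K/k}$ is free on $df_j,\dots,df_n$, and
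Lemma~\ref{le:tame}, applied to each factor of $K$, gives
$$
dg=\sum_{l\ge j}b_l\,df_l,\qquad b_j\in K,\qquad b_l\in\fn\ \mbox{ for } l>j.
$$
Now $\Omega_{K/k}$ is obtained from
$\Omega_{T/k}=\Omega_{S/k}/S\,d\fr_{j-1}$ by inverting the nonzero elements
of $Q$. So we can choose $e\in Q\setminus\{0\}$, and elements $B_l\in S$ with
image $eb_l$ in $K$, such that
\begin{equation}\label{eq:rel1}
e\,dg-\sum_{l\ge j}B_l\,df_l\;\in\;S\,d\fr_{j-1}.
\end{equation}
If $q_0$ is a large power of $p$, then $b_l^{q_0}\in f_jW^{-1}T$ for all
$l>j$. Write $b_l^{q_0}=f_jC_l/c^{q_0}$ with $C_l\in S$ and $c\in W$. Then
\begin{equation}\label{eq:rel2}
(cB_l)^{q_0}-e^{q_0}f_jC_l\;\in\;\fr_{j-1}\qquad(l>j).
\end{equation}
There are finitely many pairs $(j,g)$, so one $q_0$ serves for all of them.

Now take $q\ge q_0$ so large that $h^{q/q_0}\in(f_1,\dots,f_i)$ for all $i$
and all $h\in\fr_i$. Taking $q$-th roots shows that $h^{1/q_0}\in U_i$ for
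such $h$. In particular $\fr_i\subset U_i$. Taking the $q_0$-th root of
(\ref{eq:rel2}) gives
$$
cB_l\equiv e\,v_l\pmod{U_{j-1}},\qquad\mbox{where }\
v_l=(f_jC_l)^{1/q_0}\in U_j .
$$

Let $\xi$ be as in the statement. Evaluate (\ref{eq:rel1}) on $\xi$ and
multiply by $c$. The result is
$$
e\,\Bigl(c\,\xi(g)-\sum_{l>j}v_l\,\xi(f_l)\Bigr)\in U_{j-1}.
$$
Since $e$ is not a zero divisor on $R/U_{j-1}$, we get $c\,\xi(g)\in U_j$.
Since $c$ is not a zero divisor on $R/U_j$, we get $\xi(g)\in U_j$. This
holds for each generator $g$ of $\fr_j$. As $\fr_j\subset U_j$, the Leibniz
rule extends it to all of $\fr_j$. \QED

\subsection{Triangular derivations}

\begin{prop}\label{prop:tri}
Assume (\ref{eq:min}), and let the characteristic of $k$ be $0$ or greater
than $\ell$. Let $D$ be a homogeneous derivation of $S$ of degree $\le0$ such
that $Df_j\in(f_1,\dots,f_{j-1})$ for all $j$. Then $D(S)\subset I$.
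\end{prop}

\proof{} Suppose first that the characteristic is $p>\ell$. After extending
scalars, $k$ is perfect. Fix $q$ as in Lemma~\ref{le:tangent}.

\smallskip

\noindent
{\it Step 1: truncation.} A derivation $S\to R$ can take arbitrary values on
the $x_i$. So by (\ref{eq:free}) there is a unique finite expansion
$$
D=\sum_\alpha u^\alpha D_\alpha,\qquad
u^\alpha=u_1^{\alpha_1}\cdots u_n^{\alpha_n},
$$
in which the $D_\alpha:S\to R$ are homogeneous derivations with
$D_\alpha(x_i)\in H$. Let $\xi$ be the sum of those terms for which every
$\alpha_l<q$. We claim that
\begin{equation}\label{eq:tri}
\xi(f_j)\in(f_1,\dots,f_{j-1})R\qquad\mbox{for all } j.
\end{equation}
Each discarded term has the form $f_lE$ for some $l$, where $E:S\to R$ is a
homogeneous derivation of degree $\le-d_l$. If $l<j$, its value on $f_j$ lies
in the ideal in (\ref{eq:tri}). If $l\ge j$, then $E(f_j)$ has degree at most
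$d_j-d_l\le0$. It also lies in $\fm R$, because $f_j\in\fm^2$. So it
vanishes, and the claim follows.

We shall show that $\xi=0$. Then $Dx_i\in IR\cap S$, and this ideal equals
$I$ because $R$ is free over $S$.

\smallskip

\noindent
{\it Step 2: leading terms.} Suppose that $\xi\ne0$, and let $\gamma$ be the
lexicographically smallest exponent that occurs in it. For $0\le j\le n$ put
$$
\xi_j=\sum u_{j+1}^{\alpha_{j+1}}\cdots u_n^{\alpha_n}\,D_\alpha ,
$$
where the sum is over the exponents $\alpha$ of $\xi$ with
$\alpha_i=\gamma_i$ for $i\le j$. Thus $\xi_0=\xi$ and $\xi_n=D_\gamma$. By
the choice of $\gamma$, there are derivations $\eta_j:S\to R$ with
$$
\xi_{j-1}=u_j^{\gamma_j}\eta_j,\qquad \eta_j\equiv\xi_j\pmod{u_j}.
$$
We prove the following two statements by induction on $j$:
\begin{itemize}
\item[$(a_j)$] $\xi_j(\fr_j)\subset U_j$;
\item[$(b_j)$] $\xi_j(f_l)\in U_j+(f_{j+1},\dots,f_{l-1})R$ for all $l>j$.
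\end{itemize}
Statement $(a_0)$ is trivial, and $(b_0)$ is (\ref{eq:tri}).

Assume $(a_{j-1})$ and $(b_{j-1})$. Then $\xi_{j-1}$ maps $\fr_{j-1}$ and
$f_j$ into $U_{j-1}$. So does $\eta_j$, because $u_j$ is not a zero divisor
on $R/U_{j-1}$. Lemma~\ref{le:tangent} gives $\eta_j(\fr_j)\subset U_j$,
which proves $(a_j)$. For $l>j$ we know that
$$
u_j^{\gamma_j}\,\eta_j(f_l)\in
(u_1,\dots,u_{j-1},\,u_j^q,\dots,u_{l-1}^q)R .
$$
Comparing monomials in (\ref{eq:free}), we find that
$$
\eta_j(f_l)\in
(u_1,\dots,u_{j-1},\,u_j^{q-\gamma_j},\,u_{j+1}^q,\dots,u_{l-1}^q)R .
$$
As $\gamma_j<q$, this proves $(b_j)$.

Statement $(a_n)$ says that $D_\gamma(x_i)\in U_n$ for all $i$. But
$D_\gamma(x_i)\in H$, and $H\cap U_n=0$. Hence $D_\gamma=0$, a contradiction.

\smallskip

\noindent
{\it Step 3: characteristic zero.} Suppose that some $Dx_i$ is not in $I$.
Choose identities $Df_j=\sum_{l<j}N_{jl}f_l$, and express a power of each
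variable as a combination of the $f_j$. Let $C\subset k$ be a finitely
generated subring over which the $f_j$, the derivation $D$ and all these
identities are defined. Then $C[x_1,\dots,x_n]/(f_1,\dots,f_n)$ is a finite
$C$-module. After inverting one element of $C$, we may assume that this
module is free of rank $\ell$, that one coordinate of $Dx_i$ in it is a unit,
and that $\ell!$ is a unit. The quotient of $C$ by any maximal ideal is a
finite field of characteristic greater than $\ell$. Over it we obtain a
counterexample to the case already proved. \QED

\subsection{The automorphism group}

\proof{ of Theorem~\ref{thm:alg}} A homogeneous derivation of $A$ lifts to a
derivation $D$ of $S$ of the same degree, with $D(I)\subset I$.

$(i)$ If the degree is negative, then $Df_j$ is an element of $I$ of degree
less than $d_j$. So it lies in $(f_1,\dots,f_{j-1})$, and
Proposition~\ref{prop:tri} applies.

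$(ii)$ Suppose that $D$ has degree $0$ and is nilpotent on $A$. Since
$I\subset\fm^2$, it is nilpotent on $\fm/\fm^2$, and hence on each
$\fm^i/\fm^{i+1}$. It is therefore nilpotent on each graded piece of $S$, and
so on $I/\fm I$. Replace the relations of each degree by linear combinations,
so that $D$ acts on $I/\fm I$ by a strictly triangular matrix. The elements of
$\fm I$ of degree $d_j$ lie in $(f_1,\dots,f_{j-1})$. Thus
Proposition~\ref{prop:tri} applies again.

$(iii)$ We may assume that $k=\bar k$ and $\ell>1$. The Hilbert series of $A$
is a nonconstant polynomial dividing $\prod(1-t^{d_j})$, so it has a root on
the unit circle. By the triangle inequality, its largest coefficient $h$ is
at most $\ell/2$.

Let $\phi\in G$ be unipotent. Then $(\phi-1)^h=0$, and we can form the
polynomial
$$
\phi_t=\sum_{m<h}\binom tm(\phi-1)^m\;\in\;\End(A)[t].
$$
Its value at a nonnegative integer $t$ is $\phi^t$. For $a,b\in A$, the
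polynomial $\phi_t(ab)-\phi_t(a)\phi_t(b)$ has degree less than $\ell$. It
vanishes at $t=0,1,\dots,\ell$, and these are distinct in $k$. So it is zero.
Differentiating at $t=0$ shows that
$$
\sum_{0<m<h}\frac{(-1)^{m-1}}{m}(\phi-1)^m
$$
is a derivation. It is nilpotent of degree $0$, so it vanishes by $(ii)$. It
is also the product of $\phi-1$ with an invertible operator. Hence $\phi=1$.

By the Jordan decomposition, all elements of the linear algebraic group $G$
are semisimple. A connected group with this property is a torus
\cite[\S11]{Bo}. The Jordan decomposition passes to $G/G^0$, so in
characteristic $p$ this finite group has no element of order $p$. \QED

\section{Splitting of cohomology}

When the monodromy is trivial, the first nonzero differential of the spectral
sequence yields a derivation of $H^*(F)$ of negative degree \cite{Bl,Me}. In
general one needs a criterion in the cohomology of $B$ with local
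coefficients. The one below is in the spirit of \cite{D1}.

Let the coefficient ring $L$ be a field, or a subring of $\Q$ if $F$ is a
finite complex. Assume that $A=H^*(F;L)$ is evenly graded and free of finite
rank. For $r\ge2$ consider the map
$$
\beta_r:\End^{1-r}(A)\to\Hom^{1-r}(A\otimes A,A),\qquad
(\beta_r\theta)(a\otimes b)=\theta(ab)-\theta(a)b-a\,\theta(b),
$$
where the superscript is the degree. This is a map of $\pi_1(B)$-modules. Its
kernel consists of the derivations of degree $1-r$.

\begin{lemma}\label{le:crit}
Suppose that for each $r\ge2$ the map $\beta_r$ induces an injection on
$H^r(B;\,\cdot\,)$. Then the conclusion of Theorem~\ref{thm:split}$(ii)$
holds for all local systems of free $L$-modules of finite rank.
\end{lemma}

\proof{} Let $E_r(\Vv)$ be the spectral sequence that converges to
$H^*(P;\pi^*\Vv)$. It is natural in $\Vv$, and
$E_2^{s,t}(\Vv)=H^s(B;\Vv\otimes\Hh^t)$. Cup product gives pairings
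$E_r(\Vv)\otimes E_r(\Ww)\to E_r(\Vv\otimes\Ww)$ that satisfy the Leibniz
rule. Let $\Hh_t$ be the dual of $\Hh^t$, and let
$\iota_t\in E_2^{0,t}(\Hh_t)$ be the identity section of $\End(\Hh^t)$.

Any $c\in E_2^{s,t}(\Vv)$ can also be read as a class
$\bar c\in E_2^{s,0}(\Vv\otimes\Hh^t)$ on the bottom row. We recover $c$ from
$\bar c\cdot\iota_t$ by the contraction $\Hh^t\otimes\Hh_t\to L$. All
differentials vanish on the bottom row. So if $d_2,\dots,d_{r-1}$ vanish for
all $\Vv$, then $d_r$ vanishes for all $\Vv$ provided that the classes
$$
\delta_t=d_r\iota_t\;\in\;H^r\bigl(B;\Hom(\Hh^t,\Hh^{t+1-r})\bigr)
$$
are zero.

Let $\mu:\Hh_{a+b}\to\Hh_a\otimes\Hh_b$ be the transpose of the product on
$A$. Then $\mu_*\iota_{a+b}=\iota_a\cdot\iota_b$. Applying $d_r$ gives
$$
\mu_*\delta_{a+b}=\delta_a\cdot\iota_b+\iota_a\cdot\delta_b ,
$$
with no signs because $A$ is evenly graded. This says that $\beta_r$ sends
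the class $\sum_t\delta_t\in H^r(B;\End^{1-r}(A))$ to zero. By hypothesis
each $\delta_t$ vanishes. Degeneration follows by induction on $r$.

Choose $e_t\in H^t(P;\pi^*\Hh_t)$ that restricts to $\iota_t$ on the fiber.
Send $c\in H^{m-t}(B;\Vv\otimes\Hh^t)$ to the contraction of
$\pi^*c\cup e_t$. The sum of these maps over $t$ is natural in $\Vv$. It
respects the filtrations and induces the identification of $E_2$ with
$E_\infty$. So it is an isomorphism. \QED

\proof{ of Theorem~\ref{thm:split}} Here $\dim_kA=\chi(F)$, so
Theorem~\ref{thm:alg} applies. Let $\Gamma\subset G$ be the image of
$\pi_1(B)$. Its elements are diagonalizable over $\bar k$, and
$\Gamma\cap G^0$ is an abelian normal subgroup whose index divides the order
of $G/G^0$.

Let $M$ be one of the $\Gamma$-modules $H^t(F;k)$ or
$\Hom^{1-r}(A\otimes A,A)$. Since $\Gamma\cap G^0$ lies in a torus, it acts
diagonalizably on $M\otimes\bar k$. Its index is invertible in $k$, so
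averaging over its cosets shows that $M\otimes\bar k$ is a semisimple
$\Gamma$-module. Hence $M$ is semisimple. This proves $(i)$.

By Theorem~\ref{thm:alg}$(i)$ the map $\beta_r$ is injective. Its target is
semisimple, so it has a $\Gamma$-equivariant left inverse. It therefore
induces an injection on cohomology, and Lemma~\ref{le:crit} gives $(ii)$.
\QED

\proof{ of Corollary~\ref{cor:int}} Each residue field of $L$ at a maximal
ideal has characteristic $p>\chi(F)$, and $A/pA$ is a complete intersection
of dimension $\chi(F)$. By Theorem~\ref{thm:alg}$(i)$, the map $\beta_r$ is
injective modulo each such $p$. As a map between free $L$-modules of finite
rank, it therefore has a left inverse. The monodromy is trivial, so
Lemma~\ref{le:crit} applies. \QED

\begin{ex}\label{ex:p}\rm
Consider the Hamiltonian bundle
$$
\CP^{p-1}=PU(p)/U(p-1)\longrightarrow BU(p-1)\longrightarrow BPU(p).
$$
Its fiber has cohomology $\F_p[x]/(x^p)$ and Euler characteristic $p$. The
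group $H^3(BPU(p);\F_p)$ is nonzero, whereas the total space has no odd
cohomology. So the spectral sequence does not degenerate over $\F_p$. The
derivation responsible is $d/dx$.
\end{ex}

\section{The group of self-equivalences}

We use the theorem of Sullivan \cite{Su} and Wilkerson \cite{Wi} in the
following form. If $F$ is a finite simply connected complex with
rationalization $F_\Q$, then $\Ee(F)$ is finitely generated and the map
$\Ee(F)\to\Ee(F_\Q)$ has finite kernel.

\medskip

\proof{ of Theorem~\ref{thm:self}} Put $A=H^*(F;\Q)$. The minimal model
$\Lambda V$ of $F$ is the Koszul complex of a minimal presentation of $A$,
and the projection $\Lambda V\to A$ is a quasi-isomorphism \cite{Ha}. So
homotopy classes of self-maps of $F_\Q$ correspond to homotopy classes of
maps $\Lambda V\to A$. Such a map kills the odd generators, and is therefore
determined by its effect on cohomology. It follows that $\Ee(F)$ acts on $A$
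with finite kernel. Let $G$ be the group of graded automorphisms of
$A\otimes\C$.

$(i)$ The inverse image $\Ee'$ of $G^0$ has finite index in $\Ee(F)$, so it
is finitely generated. Since $G^0$ is a torus, the commutator subgroup of
$\Ee'$ is finite. Each generator of $\Ee'$ then has finitely many conjugates.
Hence the center of $\Ee'$ has finite index, and it is the required subgroup.

$(ii)$ The space of indecomposables of $A$ is $V^{\rm even}$. It is dual to
$\pi_{\rm even}(F)\otimes\Q$ and lies in degrees $\le\dim F$. An element of
$\Ee_\#(F)$ acts trivially on it, and so acts unipotently on $A$. By
Theorem~\ref{thm:alg}$(iii)$ it acts trivially on $A$.

$(iii)$ The torus $G^0$ contains the automorphisms that multiply elements of
degree $i$ by $t^i$, for $t\in\C^*$. Only finitely many of these preserve the
lattice of integral classes. So $\Ee(F)$ is finite unless $\dim G^0\ge2$.

Suppose that $\dim G^0\ge2$. Choose a minimal presentation of $A\otimes\C$ in
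which the generators and relations are eigenvectors of $G^0$. The action is
faithful, so the weights of the $x_i$ span a real vector space of dimension
at least $2$. They lie in an open half space because the degrees are
positive. Take an extremal ray of the cone that they generate, and let
$x_1,\dots,x_m$ be the variables whose weights lie on it. Then $0<m<n$, and a
nonconstant monomial has its weight on this ray exactly when it involves only
$x_1,\dots,x_m$. Each $f_j$ therefore lies either in $\C[x_1,\dots,x_m]$ or
in the ideal $(x_{m+1},\dots,x_n)$. At least $m$ relations are of the first
kind, since $(A\otimes\C)/(x_{m+1},\dots,x_n)$ is finite dimensional. So
$A\otimes\C$ is decomposable. \QED

\begin{ex}\label{ex:inf}\rm
Let $F=(S^2\vee S^2)\cup e^4$ have cup product form ${\rm diag}(2,-1)$ in a
basis $a,b$ of $H^2(F;\Z)$. Then $H^*(F;\Q)=\Q[a,b]/(ab,\,a^2+2b^2)$. The map
$$
a\mapsto3a+4b,\qquad b\mapsto2a+3b
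$$
is an isometry of infinite order. The corresponding self-map of $S^2\vee S^2$
preserves the attaching class, and so extends to a self-equivalence of $F$.
Thus infinite monodromy occurs. Over $\C$ the algebra decomposes as
$\C[x,y]/(x^2,y^2)$, where $x,y=a\pm\sqrt2\,b$.
\end{ex}

\section{More general fibers}

In this section $k$ has characteristic $0$. Let $J\subset\fm$ be any
homogeneous ideal of $S$ such that $Z=S/J$ is finite dimensional. Write
$J_{\le t}$ for the ideal generated by the elements of $J$ of degree $\le t$,
and put
$$
t_j=\min\{t:\ \dim S/J_{\le t}\le n-j\},\qquad
\sigma(J)=\sum_{j=1}^nt_j-\sum_{i=1}^nw_i .
$$
Here $\dim$ is the Krull dimension. For a complete intersection, $\sigma(J)$
is the top degree of $Z$.

We grade the module $\Omega_Z$ of K\"ahler differentials by $\deg dx_i=w_i$.
Let $Z^\vee$ be the linear dual of $Z$, graded so that its part of degree $i$
is dual to $Z_{N-i}$, for some fixed $N$. Since $\Hom_Z(\Omega_Z,Z^\vee)$ is
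the linear dual of $\Omega_Z$, we have
\begin{equation}\label{eq:dual}
\{\mbox{derivations } Z\to Z^\vee \mbox{ of degree } e\}\;\cong\;
\Hom_k\bigl((\Omega_Z)_{N-e},\,k\bigr).
\end{equation}

\subsection{A vanishing theorem}

\begin{prop}\label{prop:omega}
Both $Z$ and $\Omega_Z$ vanish in all degrees greater than $\sigma(J)$.
\end{prop}

\proof{} For a complete intersection this follows from Poincar\'e duality,
(\ref{eq:dual}) and Theorem~\ref{thm:alg}$(i)$. In general $J$ need not
contain a regular sequence of degrees $t_1,\dots,t_n$. We produce one by
adjoining variables of degree $1$.

Choose a common multiple $M$ of the $w_i$ such that all $x_i^{M/w_i}$ lie in
$J$. Let $z_1,\dots,z_n$ have degree $1$, and put
$$
T=S[z_1,\dots,z_n]\big/\bigl(z_i^M-x_i^{M/w_i}:\ 1\le i\le n\bigr).
$$
This ring is finite over $S$. We choose elements $h_j\in JT$ of degree $t_j$,
one at a time, so that $\dim T/(h_1,\dots,h_j)\le n-j$.

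Let $\fp$ be a minimal prime of $(h_1,\dots,h_{j-1})$ with
$\dim T/\fp=n-j+1$. Since $\dim T/J_{\le t_j}T\le n-j$, some homogeneous
$a\in J$ of degree $\le t_j$ lies outside $\fp$. Since $\dim T/\fp>0$, some
$z_i$ lies outside $\fp$. Then $az_i^{t_j-\deg a}$ is an element of $JT$ of
degree $t_j$ outside $\fp$. There are finitely many such primes and $k$ is
infinite. So there is an $h_j$ that avoids them all.

The algebra $A=T/(h_1,\dots,h_n)$ is a complete intersection with $2n$
generators. Its top degree is $\sigma(J)+n(M-1)$. It maps onto
$T/JT=Z\otimes C$, where
$$
C=k[z_1,\dots,z_n]/(z_1^M,\dots,z_n^M)
$$
has top degree $n(M-1)$. Likewise $\Omega_A$ maps onto $\Omega_Z\otimes C$.
As $A$ and $\Omega_A$ vanish above degree $\sigma(J)+n(M-1)$, the result
follows. \QED

\begin{cor}\label{cor:defect}
Suppose that $H^*(F;\Q)=S/J$ is evenly graded and satisfies Poincar\'e
duality with top degree $N$. Put $\epsilon=\sigma(J)-N\ge0$. Then every
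fibration with fiber $F$ over an $(\epsilon+1)$-connected base is c-split
over $\Q$.
\end{cor}

\proof{} We apply Lemma~\ref{le:crit}. The base is simply connected, and its
cohomology vanishes in degrees $2\le r\le\epsilon+1$. For $r>\epsilon+1$ the
map $\beta_r$ is injective, by (\ref{eq:dual}) and
Proposition~\ref{prop:omega}. \QED

\subsection{Purity}

\proof{ of Theorem~\ref{thm:pure}} The minimal model $(\Lambda V,d)$ has even
generators $x_1,\dots,x_n$ and odd generators $y_0,\dots,y_n$. Put
$S=\Q[x_1,\dots,x_n]$, $w_i=\deg x_i$ and $d_j=\deg y_j+1$. Order the $y_j$
so that $d_0\le\dots\le d_n$. Simple connectivity gives $d_0\ge4$.

Define the {\it weight} of a monomial to be its number of odd factors. Then
$$
d=\p_{-1}+\p_1+\p_3+\cdots,
$$
where the derivation $\p_m$ raises the weight by $m$. The complex
$(\Lambda V,\p_{-1})$ is the Koszul complex of the polynomials
$f_j=\p_{-1}y_j\in S$. By \cite{Ha} (see also \cite[\S\S32, 38]{FHT}), its
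cohomology is finite dimensional and satisfies Poincar\'e duality with top
degree
$$
N=\sum_{j=0}^nd_j-\sum_{i=1}^nw_i-1 .
$$

Write $H_m$ for the part of this cohomology of weight $m$. Then $H_0=Z=S/J$,
where $J=(f_0,\dots,f_n)$. This ideal has height $n$ and $n+1$ generators, so
$H_m=0$ for $m\ge2$ \cite[\S1.6]{BH}. Since $N$ is odd, duality identifies
$H_1$ with $Z^\vee$ as a $Z$-module.

By Krull's theorem $\dim S/(f_0,\dots,f_j)\le n-j$, so $t_j\le d_j$. Hence
$$
N-1\;\ge\;\sigma(J)+d_0-2\;>\;\sigma(J).
$$
It follows from (\ref{eq:dual}) and Proposition~\ref{prop:omega} that
\begin{equation}\label{eq:noder}
\mbox{every derivation } Z\to H_1 \mbox{ of degree $1$ is zero.}
\end{equation}

Suppose that $d\ne\p_{-1}$, and let $m\ge1$ be least with $\p_m\ne0$. Then
$d^2=0$ gives $\p_{-1}\p_m+\p_m\p_{-1}=0$. We construct a derivation $\eta$
of degree $0$, raising the weight by $m+1$, such that
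\begin{equation}\label{eq:eta}
\p_{-1}\eta-\eta\,\p_{-1}=\p_m .
\end{equation}

Each $\p_mx_i$ is a $\p_{-1}$-cycle of weight $m$. If $m\ge3$ it is a
boundary. If $m=1$, consider the derivation $S\to H_1$ given by
$a\mapsto[\p_1a]$. It kills each $f_j$, because
$\p_1f_j=-\p_{-1}\p_1y_j$. So it descends to $Z$, and it vanishes by
(\ref{eq:noder}). In both cases we can choose $\eta x_i$ with
$\p_{-1}\eta x_i=\p_mx_i$. This defines $\eta$ on $S$, where (\ref{eq:eta})
now holds.

The element $\p_my_j+\eta f_j$ is then a $\p_{-1}$-cycle of weight
$m+1\ge2$. So it is a boundary, and we take $\eta y_j$ to be a primitive of
it. This gives (\ref{eq:eta}) on all generators.

The weight is at most $n+1$, so $\eta$ is nilpotent and $e^\eta$ is an
automorphism of $\Lambda V$. By (\ref{eq:eta}), the differential
$e^\eta\,d\,e^{-\eta}$ differs from $\p_{-1}$ only by terms that raise the
weight by more than $m$. After finitely many such steps $d$ becomes
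$\p_{-1}$, which is pure. \QED

\begin{ex}\label{ex:nonpure}\rm
Take generators $x,u,v,y$ of degrees $2,3,3,5$, with $dx=du=dv=0$ and
$dy=x^3+uv$. The cohomology is $\Lambda(x,u,v)/(x^3+uv)$, so this model is
elliptic with $\chi_\pi=-2$. It has $b_3=2$ and $[x]^3\ne0$. A pure elliptic
model with the same generators and $b_3=2$ would have $du=dv=0$ and
$dy=cx^3$ with $c\ne0$, so that $[x]^3=0$. Thus Theorem~\ref{thm:pure} does
not extend to $\chi_\pi=-2$.
\end{ex}

\end{document}
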